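# Area-minimizing foliations of tori in arbitrary dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic Riemannian metric on $\mathbb R^N$ admits an area-minimizing hypersurface at bounded distance from every hyperplane. In higher codimension the maximum principle is lost, and the analogous statement is false in general. A recent theorem of Nguyen shows that a Diophantine linear foliation of a flat torus persists, under small changes of the metric, as a foliation by stationary submanifolds. In intermediate dimensions, however, such foliations can have unstable leaves. We prove that near a flat metric the leaves minimize area among all integral currents, in every dimension and codimension. Following an approach to incommensurate materials, we relax an energy density over periodic hull functions and then study the offset energy of a single leaf. Up to a closed form, the offset energy is comparable to the Euclidean excess at all scales. This yields a smooth calibration, uniqueness of the mass minimizer in the real homology class, and a classification of the plane-like minimizers of multiplicity one. Finally, we show that the Diophantine condition is necessary: for any other plane, a generic metric has no area-minimizing foliation that is bi-Lipschitz conjugate to the linear one.

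**Contents.** 1 Introduction · 2 Preliminaries and notation · 3 Hull-based relaxation · 4 Stability under arbitrary perturbations · 5 Asymptotic analysis · 6 Non-Diophantine planes

## 1 Introduction

A complete submanifold of $\mathbb R^N$ has infinite area, so minimality is a statement about differences. One subtracts its area from that of a compactly supported deformation $v$ and expands,
$$\Delta E(v)=\delta\Delta E(0)[v]+\tfrac12\,\delta^2\Delta E(0)[v,v]+\dots$$
The submanifold is *stationary* if the first term vanishes, and *stable* if, in addition, the second is nonnegative. It is *area-minimizing* if the full difference is nonnegative for competitors of any size and topology.

Now let the metric be periodic and fix a $k$-plane $P$. A basic question of Aubry–Mather theory is whether some area minimizer stays at bounded distance from $P$. For hypersurfaces the answer is always yes, by work of Morse and Hedlund [12], Moser [15], Bangert [2, 3], and Caffarelli and de la Llave [4]. Moser [16] also proved that Diophantine linear foliations by hypersurfaces persist under small perturbations. A foliation by stationary hypersurfaces is calibrated by its own volume form, so its leaves minimize automatically.

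In higher codimension minimizers are no longer ordered. Hedlund [12] found a metric on the three-torus whose minimizing geodesics run in only three directions. For $k=1$ and nearly flat metrics, KAM theory and the Weierstrass theory of fields still produce minimizers. For $2\le k\le N-2$, neither the ordering nor this field theory is available. We have two goals:

1. Construct and classify plane-like area minimizers for all nearly flat metrics, in any dimension and codimension.
2. Determine exactly the planes for which they form a foliation smoothly conjugate to the linear one.

The closest earlier results concern solutions of the equations rather than minimizers. Moser [17] treated pseudoholomorphic foliations, and Chierchia and Falcolini [5] treated semilinear elliptic systems. Very recently, Nguyen [20] extended Moser's stability theorem to arbitrary codimension: for Diophantine $P$ and every nearly flat metric, he obtains a smoothly conjugate foliation by stationary submanifolds. Stationarity does not imply minimality here. As we will see, when $2\le k\le N-2$ a smooth stationary Diophantine foliation can have only unstable leaves. To our knowledge, it has been open whether a general nearly flat metric has any plane-like minimizer in these dimensions.

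Our approach comes from the study of phonons in incommensurate bilayers by Hott, Watson and Luskin [13], who build on [8]. They use two functionals:

1. An *energy density*, defined on periodic hull functions by an ergodic theorem, which determines the relaxed state.
2. An *offset energy* relative to that state, which is tested against decaying perturbations.

They then ask when stability passes from one functional to the other. We apply this scheme to the area functional and pass in both directions.

In Section 2 we show that stability of the offset energy of one leaf implies coercivity of the energy density. In Section 3 we use this to continue any strictly stable Diophantine foliation to nearby metrics. For a flat reference metric this step is Nguyen's theorem. We include a short proof because we need general reference metrics and continuous dependence.

**Return to the offset energy.** Section 4 contains the main step. In coordinates that straighten the relaxed foliation of a nearly flat metric $g$, we construct a smooth closed $k$-form $\Omega$ with
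$$\tfrac{1-\eta}2\,|\xi-\xi_0|^2\ \le\ |\xi|_g-\Omega(\xi)\ \le\ \tfrac{1+\eta}2\,|\xi-\xi_0|^2 .$$
Here $\xi$ is any unit simple $k$-vector, $\xi_0$ orients $P$, and $\eta$ is small. The lower bound shows that the leaves minimize area. The two-sided bound is scale invariant, and in Section 5 it yields a Liouville theorem. In Section 6 we prove the converse, so that
$$P\text{ is Diophantine}\iff\begin{array}{l}\text{every nearly flat metric has an area-minimizing}\\ \text{foliation smoothly conjugate to the planes parallel to }P.\end{array}$$

The existence results are perturbative, as Hedlund's example requires. The classification assumes multiplicity one and Euclidean area growth. The converse excludes bi-Lipschitz conjugacies but not merely continuous ones.

## 2 Preliminaries and notation

### 2.1 Lattices

Let $\mathcal R\subset\mathbb R^N$ be a lattice, $\mathcal R^*=\{\kappa:\kappa\cdot\mathcal R\subset2\pi\mathbb Z\}$, and $\mathbb T=\mathbb R^N/\mathcal R$. We write $\langle\cdot\rangle$ for the mean over $\mathbb T$. Metrics are smooth and periodic, and the space of metrics carries the $C^\infty$ topology.

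After a rotation, $P=\mathbb R^k\times\{0\}$ and $z=(x,y)\in\mathbb R^k\times\mathbb R^n$, with $k,n\ge1$. Let $\mathcal F_P$ be the foliation by the planes $y=\text{const}$. We abbreviate
$$D_a=\partial/\partial x_a,\qquad \nabla_j=\partial/\partial y_j,\qquad \Delta_x=D_aD_a,\qquad dx=dx_1\wedge\dots\wedge dx_k,$$
and sum over repeated indices.

**Assumption 1 (Diophantine plane).** There are $\gamma>0$ and $\tau\in\mathbb N$ such that $|\kappa_x|\ge\gamma|\kappa|^{-\tau}$ for all $\kappa=(\kappa_x,\kappa_y)\in\mathcal R^*\setminus\{0\}$.

Almost every plane satisfies this condition. It implies that $\Delta_x$ is invertible on smooth functions of mean zero, with a loss of $2\tau$ derivatives. We set $\Delta_x^{-1}1=0$. It also implies Weyl's ergodic theorem: for $f\in C(\mathbb T)$, $\zeta\in C_c(\mathbb R^k)$ and every $y$,
$$\lim_{R\to\infty}R^{-k}\int\zeta(x/R)f(x,y)\,dx=\langle f\rangle\int\zeta .\tag{2.1}$$

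### 2.2 Energy functionals

For $p=(p_1,\dots,p_k)\in(\mathbb R^n)^k$ put
$$\xi(p)=(e_1,p_1)\wedge\dots\wedge(e_k,p_k),\qquad \xi_0=\xi(0),\qquad F_g(z,p)=|\xi(p)|_{g(z)} .$$
Thus $F_g$ is the area integrand for graphs over $P$.

**Energy density.** A *hull function* $h\in C^\infty(\mathbb T;\mathbb R^n)$ with small gradient defines a diffeomorphism $\Phi_h(x,y)=(x,y+h(x,y))$. By (2.1), every leaf of $\Phi_h(\mathcal F_P)$ has area
$$e_g(h)=\langle F_g(\Phi_h,Dh)\rangle$$
per unit volume of $P$. The first variation of $e_g$ is
$$\mathcal N_g(h)=-D_a\big[F_{p_a}(\Phi_h,Dh)\big]+F_y(\Phi_h,Dh).$$
All leaves are stationary if and only if $\mathcal N_g(h)=0$.

**Offset energy.** For $v\in C_c^\infty(\mathbb R^k;\mathbb R^n)$, the offset energy of a leaf of $\mathcal F_P$ is
$$\Delta E_y(v)=\int\big[F_g\big((x,y+v),Dv\big)-F_g\big((x,y),0\big)\big]\,dx .$$

### 2.3 Minimizers and calibrations

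We use standard facts about currents [7]. We write $\mathbf M_g$ for the $g$-mass, and $\mathbf M$, $\|T\|$, $\vec T$ for the Euclidean mass, mass measure and orientation.

A locally integral $k$-cycle $T$ in $\mathbb R^N$ is *$g$-minimizing* if
$$\mathbf M_g(T\llcorner A)\le\mathbf M_g(T\llcorner A+X)$$
for all bounded Borel sets $A$ and all compactly supported integral cycles $X$.

Given a metric $g$ and a $k$-form $\Omega$, define the *excess density*
$$W(z,\xi)=|\xi|_{g(z)}-\Omega_z(\xi).$$
For the Euclidean metric $g_0$ and $\Omega=dx$ we call it $W_0$. On unit simple vectors, $W_0(\xi)=\frac12|\xi-\xi_0|^2$.

**Definition 2.1.** A smooth closed $k$-form $\Omega$ on $\mathbb T$ is a *strict calibration* for $g$ if $W(z,\xi_0)=0$ and, for some $c>0$, $W(z,\xi)\ge cW_0(\xi)$ for all $z$ and all simple $\xi$. A foliation $\Phi(\mathcal F_P)$ is *strictly calibrated* if $\Phi^*g$ has a strict calibration.

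Conjugacies $\Phi$ are always taken homotopic to the identity.

### 2.4 Transfer of stability

**Assumption 2 (Phonon stability of a leaf).** The metric $g_*$ satisfies $\mathcal N_{g_*}(0)=0$, and there are $y$ and $\nu>0$ such that
$$\delta^2\Delta E_y(0)[v,v]\ge\nu\int|Dv|^2\qquad\text{for all }v\in C_c^\infty(\mathbb R^k;\mathbb R^n).$$

**Lemma 2.2.**

1. A metric with a strict calibration satisfies Assumption 2.
2. Under Assumptions 1 and 2, $\delta^2e_{g_*}(0)[w,w]\ge\nu\langle|Dw|^2\rangle$ for all $w\in C^\infty(\mathbb T;\mathbb R^n)$.

*Proof.* (1) By Stokes' theorem,
$$\Delta E_y(v)=\int W\big((x,y+v),\xi(Dv)\big)\,dx .$$
This is at least $c'\int|Dv|^2$ when $|Dv|\le1$. Apply the inequality to $tv$ and let $t\to0$.

(2) Both second variations integrate the same quadratic expression in a function and its $x$-gradient, with periodic coefficients. Insert $v(x)=\zeta(x/R)w(x,y)$ in Assumption 2, where $0\ne\zeta\in C_c^\infty$, and divide by $R^k$. Terms containing a derivative of the cutoff are $O(R^{-1})$. The remaining terms converge by (2.1). ∎

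## 3 Hull-based relaxation

### 3.1 The linearized operator

We factor the linearization through the translation modes, as in the Lagrangian approach to KAM theory [16, 22]. For systems this leaves an antisymmetric first-order term. We put that term in divergence form using a skew potential, a standard device in homogenization.

Fix $g$ and a small $h$. Let $\mathcal N=\mathcal N_g(h)$, and let $\mathcal L$ be the derivative of $\mathcal N_g$ at $h$. With all derivatives of $F$ evaluated at $(\Phi_h,Dh)$, put
$$M=I+\nabla h,\qquad \Pi_a=F_{p_a},\qquad Z=M^T\nabla\mathcal N,\qquad A_{ab}=M^TF_{p_ap_b}M,$$
$$B_a=(\nabla\Pi_a)^TM-M^T\nabla\Pi_a,\qquad \Gamma_{ab}=\Delta_x^{-1}(D_aB_b-D_bB_a).$$
Finally, let $\tilde A=A-\Gamma$ and $Sv=-D_a(\tilde A_{ab}D_bv)$.

**Lemma 3.1.** Under Assumption 1, we have $\langle M^T\mathcal N\rangle=0$ and
$$M^T\mathcal L(Mv)=Sv+Zv+\big(D_b\Delta_x^{-1}(Z-Z^T)\big)D_bv .\tag{3.1}$$

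*Proof.* Replacing $h$ by $h(x,y+s)+s$ translates both $\mathcal N_g(h)$ and the integrand of $e_g$. Differentiating at $s=0$ gives
$$\langle M^T\mathcal N\rangle=0,\qquad \mathcal LM=\nabla\mathcal N.$$

The chain rule gives $\nabla\Pi_a=F_{p_ap_b}D_bM+F_{p_ay}M$. Hence
$$\mathcal L(Mv)=(\nabla\mathcal N)v-D_a(F_{p_ap_b}MD_bv)-(\nabla\Pi_a)D_av+F_{yp_b}MD_bv .$$
We multiply by $M^T$ and use the transposed chain rule to obtain
$$M^T\mathcal L(Mv)=-D_a(A_{ab}D_bv)+B_aD_av+Zv .$$

The left side is a symmetric operator on $L^2(\mathbb T)$. Applying the right side and its adjoint to constants therefore yields $D_aB_a=Z-Z^T$.

Let $M_j$ be the columns of $M$. The $(i,j)$ entry of $B_a$ is $\nabla_i(\Pi_a\cdot M_j)-\nabla_j(\Pi_a\cdot M_i)$, so $\langle B_a\rangle=0$. It follows that
$$D_a\Gamma_{ab}=B_b-D_b\Delta_x^{-1}(Z-Z^T).$$
Since $\Gamma_{ab}=-\Gamma_{ba}$, we have $(D_a\Gamma_{ab})D_bv=D_a(\Gamma_{ab}D_bv)$. This proves (3.1). ∎

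### 3.2 Existence of the relaxed foliation

We use the following results of Hamilton [9, Theorems II.3.1.1 and III.3.3.1]. Spaces of smooth functions on $\mathbb T$, with or without a mean-zero condition, are tame Fréchet spaces. Composition and nonlinear differential operators are smooth tame maps.

**Lemma 3.2.**

1. If a smooth tame family of linear maps is invertible, and the family of inverses is continuous and tame, then the family of inverses is smooth tame.
2. Let $\mathcal A(g,h)$ be a smooth tame map between tame Fréchet spaces, defined near a zero $(g_*,h_*)$. Suppose there are smooth tame maps $V(g,h)f$, linear in $f$, and $Q(g,h)\{\alpha,f\}$, bilinear in $(\alpha,f)$, such that
$$D_h\mathcal A(g,h)\,V(g,h)f=f+Q(g,h)\{\mathcal A(g,h),f\}.$$
Then for $g$ near $g_*$ the equation $\mathcal A(g,h)=0$ has a solution $h_g$. It depends smoothly on $g$, and $h_{g_*}=h_*$.

**Theorem 3.3.** Let Assumptions 1 and 2 hold. There is a continuous map $g\mapsto h_g\in C^\infty(\mathbb T;\mathbb R^n)$, defined near $g_*$, such that $h_{g_*}=0$ and $\mathcal N_g(h_g)=0$.

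*Proof.* We apply Lemma 3.2 to $\mathcal A(g,h)=M^T\mathcal N_g(h)$, which takes values in the functions of mean zero.

1. *Coercivity.* At $(g_*,0)$ we have $S=\mathcal L$ by (3.1). Lemma 2.2 then gives $\langle v\cdot Sv\rangle\ge\nu\langle|Dv|^2\rangle$. The coefficients $\tilde A$ are a smooth tame function of $(g,h)$. On a neighborhood of $(g_*,0)$ they are therefore bounded in $C^1$, and the inequality persists with $\nu/2$.

2. *Tame inverse.* Let $\|\cdot\|_s$ be the $H^s(\mathbb T)$ norm, and let $f$ be smooth with mean zero. Assumption 1 gives $|\langle f\cdot v\rangle|\le C\|f\|_\tau\|Dv\|_0$. The Lax–Milgram theorem therefore solves $Sv=f$ uniquely in the completion of the mean-zero functions under $\|Dv\|_0$. Difference quotients in all directions commute with $D$, so, inductively in $s$,
$$\|Dv\|_s\le C_s\Big(\|f\|_{s+\tau}+\sum_{j=1}^s\|\tilde A\|_{C^j}\|Dv\|_{s-j}\Big).$$
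By interpolation, the sum is at most $C_s(\|\tilde A\|_{C^1}\|Dv\|_{s-1}+\|\tilde A\|_{C^s}\|Dv\|_0)$. Another induction gives
$$\|Dv\|_s\le C_s\big(\|f\|_{s+\tau}+\|\tilde A\|_{C^s}\|f\|_\tau\big).$$
Since $\|v\|_s\le C\|Dv\|_{s+\tau}$, the inverse $S^{-1}$ is tame. It is continuous in $(g,h)$ by the resolvent identity, and hence smooth tame.

3. *Quadratic error.* Put $Vf=Mv$ with $v=S^{-1}f$. By (3.1),
$$D_h\mathcal A\,Vf=f+Zv+\big(D_b\Delta_x^{-1}(Z-Z^T)\big)D_bv+\big(\nabla(Mv)\big)^T\mathcal N .$$
Substitute $\mathcal N=M^{-T}\alpha$ in the last three terms, including in $Z$, and subtract the mean. This defines a smooth tame bilinear map $Q\{\alpha,f\}$. For $\alpha=\mathcal A(g,h)$ the subtracted mean is zero, so the required identity holds. ∎

## 4 Stability under arbitrary perturbations

### 4.1 Construction of the calibration

Let $\mathcal I^2$ be the ideal of forms generated by the products $dy_i\wedge dy_j$. A $k$-form $\alpha$ belongs to $\mathcal I^2$ exactly when $\alpha(\xi(p))=O(|p|^2)$. Let $\iota_a$ denote contraction with $e_a$. The Poincaré–Cartan form of $\mathcal F_P$ is
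$$\chi_g=F_g(z,0)\,dx+(F_g)_{p_a^j}(z,0)\,dy_j\wedge\iota_adx .$$
It satisfies
$$F_g(z,p)-\chi_g(\xi(p))=O(|p|^2),\qquad d\chi_g\equiv\mathcal N_g(0)_j\,dy_j\wedge dx\pmod{\mathcal I^2}.\tag{4.1}$$

Thus stationarity means $d\chi_g\in\mathcal I^2$, which is Rummler's criterion [21]. A calibration must be closed, and this is a stronger requirement [11]. The next lemma removes the remaining part of $d\chi_g$ without disturbing the first relation in (4.1).

**Lemma 4.1.** Under Assumption 1, let $K=\iota_aD_a\Delta_x^{-1}$, where $D_a\Delta_x^{-1}$ acts on the coefficients of a form. Then $K$ is continuous on smooth forms and preserves $\mathcal I^2$. Moreover, $\alpha-Kd\alpha$ is closed for every $\alpha$.

*Proof.* Continuity follows from Assumption 1. The ideal is preserved because $\iota_ady_j=0$. Fourier multipliers commute with $d$ and $\iota_a$, so Cartan's formula gives
$$(dK+Kd)\alpha=D_aD_a\Delta_x^{-1}\alpha=\alpha-\langle\alpha\rangle .$$
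Hence $\alpha-Kd\alpha=\langle\alpha\rangle+dK\alpha$. ∎

**Theorem 4.2.** Let $P$ be Diophantine, and let $g_*$ have a strict calibration with excess density $W_*$. For every $\eta>0$ there is a neighborhood of $g_*$ with the following property. For each $g$ in it, the metric $\hat g=\Phi_{h_g}^*g$ has a strict calibration $\Omega$ whose excess density satisfies
$$|W(z,\xi)-W_*(z,\xi)|\le\eta\,W_0(\xi)\qquad\text{for all }z\text{ and all simple }\xi.\tag{4.2}$$
In particular, this holds for $g_*=g_0$, with $W_*=W_0$.

*Proof.* Lemma 2.2 and Theorem 3.3 provide $h_g$. We have $\mathcal N_{\hat g}(0)=0$, and $\hat g\to g_*$ as $g\to g_*$.

Let $\Omega_*$ be the calibration for $g_*$. Since $W_*$ attains its minimum $0$ at $\xi_0$, we have $\Omega_*-\chi_{g_*}\in\mathcal I^2$. Put $\alpha=\chi_{\hat g}-\chi_{g_*}$. By (4.1), $d\alpha\in\mathcal I^2$. Define
$$\Omega=\Omega_*+\alpha-Kd\alpha .$$
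By Lemma 4.1, $\Omega$ is closed, it tends to $\Omega_*$ as $g\to g_*$, and
$$\Omega-\chi_{\hat g}=(\Omega_*-\chi_{g_*})-Kd\alpha\in\mathcal I^2 .$$

Consequently $W-W_*$, viewed as a function on the compact manifold of unit simple vectors, vanishes at $\xi_0$ together with its differential. It also tends to zero in $C^2$, uniformly in $z$. Taylor's formula gives (4.2). We may assume that $\eta$ is smaller than the constant $c$ in Definition 2.1, and then $\Omega$ is strict. ∎

Pulling back by a conjugacy, we conclude that the metrics with a strictly calibrated foliation smoothly conjugate to $\mathcal F_P$ form an open set. This set contains the flat metric.

### 4.2 Minimality and uniqueness

For a general $k$-vector, $|\xi|_g$ denotes the mass norm: the minimum of $\sum|\xi_i|_g$ over decompositions of $\xi$ into simple vectors. Then $W(z,\xi)$ is the minimum of $\sum W(z,\xi_i)$ over the same decompositions. Hence inequalities between multiples of $W$ and $W_0$ extend from simple vectors to all $k$-vectors.

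Every class in $H_k(\mathbb T;\mathbb R)$ is represented by a current $T_a(\omega)=\langle\omega(a)\rangle$ with $a\in\bigwedge^k\mathbb R^N$. The *stable norm* $\|a\|_g$ is the least $g$-mass of a closed normal current in this class.

**Corollary 4.3.** In the setting of Theorem 4.2, write $\Phi=\Phi_{h_g}$.

1. Every leaf of $\Phi(\mathcal F_P)$ in $\mathbb R^N$ is $g$-minimizing. Each bounded smooth domain in a leaf is the unique mass minimizer among compactly supported normal currents with its boundary.
2. The current $\Phi_\#T_{\xi_0}$ is the unique mass minimizer in its real homology class.
3. If $g_*=g_0$ and $\eta<1$, then for all $a\in\bigwedge^k\mathbb R^N$,
$$(1-\eta)W_0(a)\le\|a\|_g-\langle\Omega(a)\rangle\le(1+\eta)W_0(a).$$

*Proof.* We work with $\hat g$ and $\mathcal F_P$.

(1) Let $\Sigma$ be a bounded piece of a leaf, and let $T=\Sigma+X$ with $X$ a compactly supported cycle. Since $X(\Omega)=0$, the offset energy is
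$$\mathbf M_{\hat g}(T)-\mathbf M_{\hat g}(\Sigma)=\int W(z,\vec T)\,d\|T\|\ge0 .$$
In the case of equality, $X=\xi_0\mu$ for a compactly supported signed measure $\mu$. The condition $\partial X=0$ reads $D\mu=0$, so $\mu=0$.

(2) The same identity holds on $\mathbb T$ for $T$ homologous to $T_{\xi_0}$. In the case of equality, $T=\xi_0\mu$ with $D\mu=0$. By Assumption 1, $\mu$ is a multiple of Lebesgue measure, and the homology class fixes the multiple.

(3) For $T$ homologous to $T_a$ we have $\mathbf M_{\hat g}(T)-\langle\Omega(a)\rangle=\int W(z,\vec T)\,d\|T\|$. The lower bound follows from (4.2) and Jensen's inequality for the sublinear function $W_0$. The upper bound follows by taking $T=T_a$. ∎

### 4.3 Unstable foliations

**Remark 4.4.** If $k=1$ or $n=1$, then $\mathcal I^2$ contains no nonzero $k$-form. For a stationary Diophantine foliation this gives $Kd\chi_g=0$, so $\chi_g$ is closed. It is then the $g$-inner product with the unit tangent $k$-vector, and hence a strict calibration. In these two classical cases, minimality is automatic.

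In all other cases it is not.

**Proposition 4.5.** Let $k,n\ge2$. For every $P$ there is a metric on $\mathbb T$ for which every leaf of $\mathcal F_P$ is stationary and unstable.

*Proof.* For $s\in C^\infty(\mathbb T)$ put
$$\vartheta_1=dx_1+D_2s\,dy_1,\qquad \vartheta_2=dx_2-D_1s\,dy_1,\qquad \vartheta_a=dx_a\quad(a\ge3).$$
Let $g=\sum\vartheta_a^2+\sum dy_j^2$ and $\omega=dx_3\wedge\dots\wedge dx_k$. Then
$$\vartheta_1\wedge\dots\wedge\vartheta_k=\big(dx-ds\wedge dy_1\wedge\omega\big)+\nabla_js\,dy_j\wedge dy_1\wedge\omega ,$$
and the form in parentheses is closed. Moreover,
$$F_g(z,p)=(\vartheta_1\wedge\dots\wedge\vartheta_k)(\xi(p))+\tfrac12|p|^2+O(|p|^3).$$
Thus $\Delta E_y$ has no linear term, and all leaves are stationary.

Put $b=\nabla_2s(\cdot,y)$. For $v=(v_1,v_2,0,\dots,0)$, an integration by parts gives
$$\Delta E_y(tv)=t^2\int\Big[\tfrac12|Dv|^2+v_2\,(D_2b\,D_1v_1-D_1b\,D_2v_1)\Big]dx+O(t^3).$$
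Take $s=\lambda\cos(\kappa\cdot z)$, where $\kappa\in\mathcal R^*$ has nonzero $x_1$ and $y_2$ components. Then $D_1b\not\equiv0$. For $\lambda=1$ we can therefore choose $v_1$, and then $v_2$, so that the second term has negative integral. That term is linear in $\lambda$, so it dominates when $\lambda$ is large. The functions $b$ on different leaves are translates of each other, so one $\lambda$ serves all leaves. ∎

## 5 Asymptotic analysis

We now show that a nearly flat metric has no other plane-like minimizers of multiplicity one. As in the Liouville theorems of Avellaneda and Lin [1] and of Moser and Struwe [18], we run a regularity argument downward from infinity. The argument is the excess decay of De Giorgi and Almgren. It applies despite the oscillating metric because the error in (4.2) is proportional to the excess itself.

### 5.1 Decay of the excess

Let $\pi(x,y)=x$, let $B_r\subset\mathbb R^k$ be the ball of radius $r$ about $0$, and let $C_r=B_r\times\mathbb R^n$. Put
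$$\operatorname{Exc}(T)=\mathbf M(T)-T(dx),\qquad \varepsilon(T,r)=r^{-k}\operatorname{Exc}(T\llcorner C_r).$$

We call a locally integral cycle $T$ *$\eta$-minimal* if $\pi$ is proper on its support, $\pi_\#T=[\![\mathbb R^k]\!]$, and
$$\operatorname{Exc}(T\llcorner C_r)\le(1+\eta)\operatorname{Exc}(T\llcorner C_r+X)\tag{5.1}$$
for all $r>0$ and all compactly supported integral cycles $X$. This notion is invariant under dilations and vertical translations.

We use the multiplicity-one case of the Lipschitz approximation in [6], which requires no minimality. Below, $C$ depends only on $N$.

**Lemma 5.1.** Let $T$ be an integral current without boundary in $C_1$, with $\pi_\#(T\llcorner C_1)=[\![B_1]\!]$. If $\varepsilon=\varepsilon(T,1)$ is sufficiently small, there is $f:B_{3/4}\to\mathbb R^n$ with $\operatorname{Lip}f\le C$ such that $T$ agrees with the graph $G_f$ over a set whose complement in $B_{3/4}$ has measure at most $C\varepsilon$.

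We have $\|T\|(A\times\mathbb R^n)=|A|+\operatorname{Exc}(T\llcorner(A\times\mathbb R^n))$ for $A\subset B_1$. Also, $F_{g_0}(p)-1$ is comparable to $|p|^2$ for bounded $p$. Hence
$$\mathbf M\big((T-G_f)\llcorner C_{3/4}\big)\le C\varepsilon,\qquad \int_{B_{3/4}}|Df|^2\le C\varepsilon .\tag{5.2}$$

**Proposition 5.2.** There is $C_*=C_*(N)$ with the following property. For every $\theta\in(0,\frac14)$ there is $\eta_0>0$ such that every $\eta_0$-minimal $T$ with $\varepsilon(T,1)\le\eta_0$ satisfies
$$\varepsilon(T,\theta)\le C_*\,\varepsilon(T,1).$$

*Proof.* Suppose this fails for some $\theta$. Then there are $\eta_j$-minimal cycles $T_j$ that violate the conclusion, with $\eta_j\to0$ and $0<\varepsilon_j=\varepsilon(T_j,1)\to0$.

Let $f_j$ be given by Lemma 5.1, translated to have mean zero. By (5.2), along a subsequence $f_j/\sqrt{\varepsilon_j}$ converges weakly in $H^1(B_{3/4})$ and strongly in $L^2$ to some $v$ with $\|v\|_{H^1}\le C$. The Lipschitz bound also gives $f_j\to0$ uniformly.

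1. *The limit is harmonic.* Let $\varphi\in C_c^\infty(B_{3/4};\mathbb R^n)$, and deform $T_j$ by $(x,y)\mapsto(x,y+t\varphi(x))$. This does not change the integral of $dx$ over $C_1$. So (5.1) implies
$$t\int\operatorname{div}_{\vec T_j}\varphi\,d\|T_j\|+O_\varphi(t^2)\ge-\eta_j\varepsilon_j .$$
By (5.2), the integral equals $\int Df_j\cdot D\varphi+O_\varphi(\varepsilon_j)$. Taking $t=\pm\sqrt{\eta_j\varepsilon_j}$ and passing to the limit gives $\int Dv\cdot D\varphi=0$. Therefore $|v|+|Dv|\le C$ on $B_{1/2}$.

2. *Choice of a slice.* Divide $B_{2\theta}\setminus B_\theta$ into $\lceil\theta^{-k}\rceil$ annuli of equal width. Along a subsequence, one fixed annulus $\{r'<|x|<r''\}$ carries Dirichlet energy of $f_j$ at most $C\theta^k\varepsilon_j$. Put $\bar r=(r'+r'')/2$. By slicing and (5.2), there is $r_j\in(\bar r,r'')$ such that
$$Y_j=\partial\big((T_j-G_{f_j})\llcorner C_{r_j}\big)$$
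is an integral cycle of mass at most $C_\theta\varepsilon_j$. For $k\ge2$, the isoperimetric inequality gives a compactly supported integral current $U_j$ with
$$\partial U_j=Y_j,\qquad \mathbf M(U_j)\le C_\theta\,\varepsilon_j^{k/(k-1)}=o(\varepsilon_j).$$
For $k=1$ the mass of $Y_j$ is an integer, so eventually $Y_j=0$ and we take $U_j=0$.

3. *Comparison.* Let $\zeta$ be a cutoff equal to $1$ on $B_{r'}$ and to $0$ outside $B_{\bar r}$. Put
$$\tilde f_j=\zeta\sqrt{\varepsilon_j}\,v+(1-\zeta)f_j .$$
For large $j$ we have $\operatorname{Lip}\tilde f_j\le C$. Since $\|f_j-\sqrt{\varepsilon_j}\,v\|_{L^2}^2=o(\varepsilon_j)$, Steps 1 and 2 give
$$\int_{B_{r_j}}|D\tilde f_j|^2\le C\theta^k\varepsilon_j+o(\varepsilon_j).$$
The current $G_{\tilde f_j}\llcorner C_{r_j}+U_j$ has the same boundary as $T_j\llcorner C_{r_j}$. Hence (5.1) yields
$$\operatorname{Exc}(T_j\llcorner C_\theta)\le C\theta^k\varepsilon_j+o(\varepsilon_j).$$

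The last constant depends only on $N$. Choosing $C_*$ larger than it gives a contradiction. ∎

### 5.2 Classification of plane-like minimizers

**Theorem 5.3.** Let $P$ be Diophantine and $0\le\beta<1$. There is a neighborhood of $g_0$ in which the following holds. Let $T$ be a $g$-minimizing cycle such that, for some $C_T$,
$$\operatorname{spt}T\subset\{|y|\le C_T(1+|x|)^\beta\},\qquad \pi_\#T=[\![\mathbb R^k]\!],\qquad \|T\|(C_R)\le C_TR^k\quad(R\ge1).$$
Then $T$ is a leaf of $\Phi_{h_g}(\mathcal F_P)$.

*Proof.* Put $\mu=(1-\beta)/2$, and choose $\theta<\frac14$ with $C_*\le\theta^{-\mu}$. Let $\eta_0$ be given by Proposition 5.2. Choose the neighborhood from Theorem 4.2 with $\eta<1$ so small that $(1+\eta)/(1-\eta)\le1+\eta_0$.

The map $\Phi_{h_g}$ preserves $x$ and moves points by a bounded amount. So we may assume that $T$ is $\hat g$-minimizing and satisfies the same hypotheses. Subtracting $\Omega$ from both sides of the minimizing inequality and using (4.2), we find that $T$ is $\eta_0$-minimal.

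For $R\ge1$, choose $r\in(R,2R)$ such that $\partial(T\llcorner C_r)$ is integral and has mass $O(R^{k-1})$. The homotopy $(x,y)\mapsto(x,ty)$ joins this cycle to $\partial[\![B_r\times\{0\}]\!]$ by a current of mass $O(R^{k-1+\beta})$. The flat disc has zero excess, so (5.1) gives
$$\varepsilon(T,R)\le C'R^{-2\mu}.$$

Fix $r\ge1$ and let $R=\theta^{-j}r$. For large $j$, we claim that
$$\varepsilon(T,\theta^iR)\le\theta^{-i\mu}C'R^{-2\mu}\qquad(0\le i\le j).$$
Indeed, the right side is at most $C'\theta^{j\mu}\le\eta_0$, so Proposition 5.2 applies at each step. Taking $i=j\to\infty$ gives $\varepsilon(T,r)=0$.

Thus $\vec T=\xi_0$ almost everywhere. Since $\partial T=0$, the current $T$ is a sum of planes parallel to $P$ with positive integer multiplicities. The condition on $\pi_\#T$ leaves a single plane. ∎

## 6 Non-Diophantine planes

We now drop Assumption 1. For curves on a two-torus, Mather [14] proved a stronger destruction theorem, and Mramor and Rink [19] treated monotone recurrence relations. The following argument works in every dimension and codimension.

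**Theorem 6.1.** Suppose $P$ is not Diophantine. Consider the metrics $g$ for which there is a bi-Lipschitz homeomorphism $\Phi$ of $\mathbb T$, homotopic to the identity, such that all leaves of $\Phi(\mathcal F_P)$ are $g$-minimizing. These metrics form a meagre set.

*Proof.* For a Lipschitz map $\Psi$ with $\Psi-\mathrm{id}$ periodic, put
$$J_g^\Psi=|D_1\Psi\wedge\dots\wedge D_k\Psi|_{g\circ\Psi},\qquad m(g)=\inf_\Psi\langle J_g^\Psi\rangle .$$

1. *From the offset energy to the energy density.* Suppose the leaves of $\Phi(\mathcal F_P)$ are minimizing. On $z+B_R\times\{0\}$, compare $\Phi$ with a map that equals $\Psi$ on the concentric ball of radius $R-1$ and interpolates to $\Phi$ in the remaining annulus. The annulus contributes area $O(R^{k-1})$. Averaging over $z\in\mathbb T$ and letting $R\to\infty$ gives $\langle J_g^\Phi\rangle\le\langle J_g^\Psi\rangle$.

   Hence $g$ belongs to one of the sets
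$$\mathcal G_L=\{g:\ \langle J_g^\Phi\rangle=m(g)\text{ for some }L\text{-bi-Lipschitz }\Phi\},\qquad L\in\mathbb N .$$
Each $\mathcal G_L$ is closed. This follows from the Arzelà–Ascoli theorem, the weak continuity of minors, the convexity of the norm, and the continuity of $m$. It remains to show that $\mathcal G_L$ has no interior.

   Fix $g\in\mathcal G_L$ and a corresponding $\Phi$. From now on, constants may depend on $g$ and $L$. Since $P$ is not Diophantine, there are $\kappa=\kappa_j\in\mathcal R^*$ with
$$|\kappa|\to\infty,\qquad |\kappa_x|\le|\kappa|^{-j}.$$
If $P$ has an exact resonance, we take multiples of it.

2. *A cheap deformation.* Fix a small $\sigma>0$. Let $\varrho>0$ be a smooth function on the circle with mean $1$, such that $(1-\cos t)\varrho(t)$ has mean at most $\sigma$. By averaging over $t_0$, we can choose $t_0$ with
$$\big\langle J_g^\Phi\,\varrho(\kappa\cdot z-t_0)\big\rangle\le m(g).$$
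Let $t\mapsto t+w(t)$ be a circle diffeomorphism that pushes $dt$ to $\varrho(t-t_0)\,dt$, and set
$$\Theta(z)=z+w(\kappa\cdot z)\,\kappa/|\kappa|^2 .$$
This diffeomorphism of $\mathbb T$ pushes $dz$ to $\varrho(\kappa\cdot z-t_0)\,dz$. It satisfies $|D_a\Theta-e_a|\le C_\sigma|\kappa|^{-j}$.

3. *The perturbed metric.* Let $f$ be the mollification of $1-\cos(\kappa\cdot\Phi^{-1}(z)-t_0)$ at scale $\sigma/(L|\kappa|)$. Then $f\ge0$ and
$$f\circ\Phi\le1-\cos(\kappa\cdot z-t_0)+\sigma,\qquad \langle f\rangle\ge L^{-N},\qquad \|f\|_{C^r}\le C_{r,\sigma}|\kappa|^r .$$
Put $\delta=|\kappa|^{-j/2}$ and $g_j=(1+\delta f)^{2/k}g$. Then $g_j\to g$ in $C^\infty$, and $J_{g_j}^\Psi=(1+\delta f\circ\Psi)J_g^\Psi$. Testing with $\Psi=\Phi\circ\Theta$ and changing variables, we obtain
$$m(g_j)\le m(g)+C\sigma\delta+C_\sigma\delta^2 .\tag{6.1}$$

4. *Conclusion.* Suppose $g_j\in\mathcal G_L$, with corresponding map $\Phi'$. Then $J_g^{\Phi'}\ge c>0$ and $\langle f\circ\Phi'\rangle\ge L^{-2N}$, so
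$$m(g_j)=\langle J_g^{\Phi'}\rangle+\delta\big\langle(f\circ\Phi')J_g^{\Phi'}\big\rangle\ge m(g)+cL^{-2N}\delta .$$
If we choose $\sigma$ small and then $j$ large, this contradicts (6.1). ∎

The space of metrics is a Baire space. Combining Theorem 4.2, Corollary 4.3 and Theorem 6.1, we obtain the characterization announced in the introduction.

**Theorem 6.2.** Let $1\le k\le N-1$, and let $P$ be a $k$-plane. The following are equivalent.

1. $P$ is Diophantine.
2. Every metric in some $C^\infty$ neighborhood of the flat metric has a foliation that is smoothly conjugate to $\mathcal F_P$ and strictly calibrated by a smooth closed form.
3. The metrics having a foliation by area minimizers that is bi-Lipschitz conjugate to $\mathcal F_P$ form a non-meagre set.

## References

[1] M. Avellaneda, F.-H. Lin, Un théorème de Liouville pour des équations elliptiques à coefficients périodiques, *C. R. Acad. Sci. Paris* 309 (1989).

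[2] V. Bangert, A uniqueness theorem for $\mathbb Z^n$-periodic variational problems, *Comment. Math. Helv.* 62 (1987).

[3] V. Bangert, Minimal foliations and laminations, *Proc. ICM Zürich 1994*.

[4] L. Caffarelli, R. de la Llave, Planelike minimizers in periodic media, *Comm. Pure Appl. Math.* 54 (2001).

[5] L. Chierchia, C. Falcolini, A note on quasi-periodic solutions of some elliptic systems, *Z. Angew. Math. Phys.* 47 (1996).

[6] C. De Lellis, E. Spadaro, Regularity of area minimizing currents I: gradient $L^p$ estimates, *Geom. Funct. Anal.* 24 (2014).

[7] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[8] C. Hainzl, M. Lewin, J. P. Solovej, The mean-field approximation in quantum electrodynamics: the no-photon case, *Comm. Pure Appl. Math.* 60 (2007).

[9] R. S. Hamilton, The inverse function theorem of Nash and Moser, *Bull. Amer. Math. Soc.* 7 (1982).

[10] R. Harvey, H. B. Lawson, Calibrated geometries, *Acta Math.* 148 (1982).

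[11] R. Harvey, H. B. Lawson, Calibrated foliations, *Amer. J. Math.* 104 (1982). For calibrations in general, see [10].

[12] G. A. Hedlund, Geodesics on a two-dimensional Riemannian manifold with periodic coefficients, *Ann. of Math.* 33 (1932).

[13] M. Hott, A. B. Watson, M. Luskin, Mathematical foundations of phonons in incommensurate materials, arXiv:2409.06151.

[14] J. N. Mather, Destruction of invariant circles, *Ergodic Theory Dynam. Systems* 8 (1988).

[15] J. Moser, Minimal solutions of variational problems on a torus, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 3 (1986).

[16] J. Moser, A stability theorem for minimal foliations on a torus, *Ergodic Theory Dynam. Systems* 8 (1988).

[17] J. Moser, On the persistence of pseudo-holomorphic curves on an almost complex torus, *Invent. Math.* 119 (1995).

[18] J. Moser, M. Struwe, On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus, *Bol. Soc. Brasil. Mat.* 23 (1992).

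[19] B. Mramor, B. Rink, On the destruction of minimal foliations, arXiv:1111.5966.

[20] H. Nguyen, Stability of Diophantine minimal foliations in arbitrary codimension, arXiv:2610.15984.

[21] H. Rummler, Quelques notions simples en géométrie riemannienne et leurs applications aux feuilletages compacts, *Comment. Math. Helv.* 54 (1979).

[22] D. Salamon, E. Zehnder, KAM theory in configuration space, *Comment. Math. Helv.* 64 (1989).
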